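\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{openprob}{Open Problem}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\textbf{Stable intersection of several affine Cantor sets}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the $k$-tuples of affine Cantor sets with convex hull $[0,1]$ and prescribed numbers of branches. We prove that, among the tuples whose dimensions add up to more than $k-1$, an open and dense set has stable intersection. The threshold is sharp, and a generic intersection has the expected dimension. More generally, linear images of the product generically have stable interior points under the dimension condition of L\'opez and Moreira.
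\end{abstract}

\section{Introduction}
Persistent homoclinic tangencies come from two Cantor sets of the line that keep a common point under perturbation (see [N] and [MY]). To ask the same of three or more sets is to ask for several coincidences at once, and much less is known about this.

The question has an arithmetic counterpart. Graham asked whether $\binom{2n}{n}$ is prime to $105$ for infinitely many $n$. This amounts to intersecting three sets with restricted digits, in the bases $3$, $5$ and $7$ (see [Yu]). A count of codimensions predicts that unrelated Cantor sets of dimensions $d_1,\dots,d_k$ meet in a set of dimension
$$D:=d_1+\dots+d_k-(k-1)$$
when $D>0$, and only trivially when $D<0$. We confirm this prediction for generic affine Cantor sets.

\medskip
\textbf{Definition.} An \emph{affine Cantor set} with $\ell\ge2$ branches is the attractor of maps $f_a(x)=r_ax+b_a$, $1\le a\le \ell$, where
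$$r_a>0,\qquad b_1=0,\qquad b_a+r_a<b_{a+1},\qquad b_\ell+r_\ell=1.$$
Its Hausdorff dimension $d$ is given by $\sum r_a^d=1$. Fix $\alpha\in(0,1]$ and put $\Lambda:=[-1,2]$. A \emph{nearby regular Cantor set} is the attractor of maps $\tilde f_a$ close to $f_a$ in $C^{1+\alpha}(\Lambda)$. It need not be affine, and it need not contain $0$ or $1$.

\medskip
\textbf{Definition.} The sets $K_1,\dots,K_k$ have \emph{stable intersection} if $\widetilde K_1\cap\dots\cap\widetilde K_k\ne\emptyset$ for all regular Cantor sets $\widetilde K_i$ sufficiently near $K_i$.

\medskip
A common point is a solution of the linear system $x_i-x_k=0$, $i<k$, and we shall treat all linear systems together. Given $v_1,\dots,v_k\in\R^m$ and $s\in\R^k$, put
$$\pi_sx:=\sum_{i=1}^k s_ix_iv_i,\qquad \rk J:=\dim\operatorname{span}\{v_j\mid j\in J\}.$$
The relevant condition on the dimensions, found by L\'opez and Moreira, is
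\begin{equation}\label{R}
\sum_{i\in I}d_i+\rk (I^c)>m\qquad\text{for every non-empty } I\subset\{1,\dots,k\}.
\end{equation}
If the opposite strict inequality holds for some $I$, then $\pi_s(K_1\times\dots\times K_k)$ has dimension less than $m$. For the system $x_i-x_k=0$, condition \eqref{R} says that $D>0$.

The earlier results closest to ours are the following.

I) Sufficiently thick Cantor sets in suitable position have a common point. See [N] for two sets, and [HKY], [Ya], [STY] for more. Thickness does not detect the threshold $D=0$: already with two branches, the dimension can be near $1$ while the thickness is near $0$.

II) Generic pairs of regular Cantor sets with $d_1+d_2>1$ have translates with stable intersection [MY]. An interval can be created in the sum of two self-similar sets with $d_1+d_2>1$ by a small self-similar perturbation, if the number of branches is allowed to grow [T]. Under a nonlinearity assumption, the sum of a given pair with $d_1+d_2>1$ has positive measure [ARW].

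III) Under \eqref{R}, the set $\pi_s(K_1\times\dots\times K_k)$ has positive measure for almost every $s$ [LM]. L\'opez and Moreira set the further goal of proving that it persistently contains open sets for typical regular Cantor sets, with simultaneous stable intersections as a consequence. See also the thesis [L], which we have not been able to consult.

Affine tuples with given numbers of branches form a finite dimensional family, so statements about generic regular Cantor sets do not apply to them. The probabilistic argument of [MY] needs an unbounded number of independent perturbations, whereas a set with two branches has only two parameters. This leaves the following problem.

\begin{problem}
Fix $k\ge3$ and the number of branches of each set. Does a generic $k$-tuple of affine Cantor sets with $D>0$ have stable intersection? More generally, does \eqref{R} generically give $\pi_s(K_1\times\dots\times K_k)$ interior points that survive perturbation?
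\end{problem}

Both answers are affirmative. By Theorem~\ref{linear}, an open and dense set of the tuples satisfying \eqref{R} has stable interior points, for all $s$ with nonzero entries. By Theorem~\ref{main}, an open and dense set of the tuples with $D>0$ has stable intersection, and no translation is needed. Moreover, for a residual set of tuples the intersection has dimension exactly $D$ if $D>0$, and is $\{0,1\}$ if $D<0$. The proofs also cover $k=2$, the setting of the affine Palis conjecture, but the results that we put forward concern $k\ge3$ and systems of several equations.

The method is to construct a recurrent compact set in the sense of [MY]. We start from a tuple whose contraction ratios are integer powers of one number. As in Pourbarat's example [P], suitable renormalizations then return exactly to the same relative scales. We show that for almost all relative scales these return maps take every point of a fixed ball into any prescribed open set. We then break the resonance slightly, so that each scale can be moved up or down at will. The paper is arranged as follows.

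In Section 2, we define recurrent sets for linear systems and show that they give stable solutions.

In Section 3, we study the return maps at a resonance.

In Section 4, we construct the recurrent sets and prove the main theorems.

\section{Basic definitions}
Fix $k\ge2$ and the number of branches of each of the $k$ sets. The tuples of affine Cantor sets form an open subset $\mathcal P$ of a Euclidean space, and the ratios $r_{i,a}$ are among the coordinates. We write $K$ both for a tuple and for the product $K_1\times\dots\times K_k$. Products of vectors of $\R^k$ are taken coordinatewise, $\R_+:=(0,\infty)$, and $|G|$ is the Lebesgue measure of a set $G$.

To a word $a_1\dots a_n$ corresponds the map $f_{a_1}\circ\dots\circ f_{a_n}$. A $k$-tuple $u$ of words, one for each $K_i$, thus gives a map $f_u(x)=r_ux+b_u$ of $\R^k$. We call $f_u([0,1]^k)$ the \emph{box} of $u$.

\medskip
\textbf{Definition.} Let $F$ be a $C^1$ map from an open subset of $\R^k$ to $\R^m$. A point $y$ is a \emph{stable value of order $d$} of $F$ on $K$ if $\widetilde K\cap\widetilde F^{-1}(\tilde y)$ is non-empty and has Hausdorff dimension at least $d$, for all regular $\widetilde K$ near $K$, all $\widetilde F$ near $F$ in the $C^1$ norm, and all $\tilde y$ near $y$.

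\medskip
A \emph{configuration} is a pair $(s,t)\in\R_+^k\times\R^m$. It stands for the equation $\pi_sx=t$. Fix $c\in(0,1)$. Substituting $f_u(x)$ for $x$ and dividing by $c$ gives the \emph{renormalization operator}
$$T_u(s,t):=c^{-1}\big(sr_u,\ t-\pi_sb_u\big).$$

\textbf{Definition.} Let $M\ge1$ be an integer. A non-empty compact set $\mathcal L$ of configurations is \emph{$(c,M)$-recurrent} for $K$ if for each $(s,t)\in\mathcal L$ there are $M$ tuples $u$, with pairwise disjoint boxes, such that $T_u(s,t)\in\operatorname{int}\mathcal L$.

\medskip
By compactness, finitely many tuples suffice, and there is a margin $\delta_0>0$ in the following sense: every configuration within $\delta_0$ of $\mathcal L$ has $M$ such images whose $\delta_0$-neighborhoods lie in $\mathcal L$. In particular, $\mathcal L$ stays $(c,M)$-recurrent on a neighborhood of $K$ in $\mathcal P$. The next statement is a version of the criterion of [MY].

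\begin{proposition}\label{stab}
Let $\mathcal L$ be $(c,M)$-recurrent for $K$. There is $\delta_1>0$ such that the following holds for all regular $\widetilde K$ near $K$. If $H:\Lambda^k\to\R^m$ is within $\delta_1$, in the $C^1$ norm, of $x\mapsto\pi_sx-t$ for some $(s,t)\in\mathcal L$, then $\widetilde K\cap H^{-1}(0)$ is non-empty and has dimension at least $\log M/\log(1/c)$.
\end{proposition}

\noindent\textbf{Proof.} We write $o(1)$ for quantities that tend to zero as $\delta_1\to0$ and $\widetilde K\to K$, uniformly in the words involved. For a concatenation $U$ of $j$ tuples from our finite family, put
$$H_U:=c^{-j}H\circ\tilde f_U,\qquad s_U:=c^{-j}s\tilde f_U'(0),\qquad t_U:=-H_U(0),$$
where $\tilde f'_U$ is the vector of derivatives of the $k$ coordinates.

The perturbed branches contract uniformly, and the logarithms of their derivatives have H\"older constant $o(1)$. Summing a geometric series shows that each entry of $\tilde f'_U$ varies on $\Lambda$ by a factor $1+o(1)$. So the $i$-th column of $DH_U$ is $s_{U,i}(v_i+o(1))$. If $(s_U,t_U)$ is within $\delta_0$ of $\mathcal L$, it follows that $H_U(x)=\pi_{s_U}x-t_U+o(1)$ on $\Lambda^k$. Hence, for $u$ in the finite family,
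$$(s_{Uu},t_{Uu})=T_u(s_U,t_U)+o(1).$$
The empty concatenation has configuration $(s,t+o(1))$. Once the errors are less than $\delta_0$, induction gives an $M$-ary tree of concatenations whose configurations, after the root, all lie in $\mathcal L$.

Consider the images under $\tilde f_U$ of the convex hull of $\widetilde K$, for $U$ in this tree. They are nested along branches, and those of level $j$ are disjoint. Their sides are comparable to $c^j$, because $s_U$ stays in a compact subset of $\R_+^k$, and $H=O(c^j)$ on them. Their limit set therefore lies in $\widetilde K\cap H^{-1}(0)$. Give each image of level $j$ the mass $M^{-j}$. A ball of radius $c^j$ meets boundedly many of them, so the mass distribution principle gives the dimension bound. $\Box$

\section{Iteration of renormalization operators at a resonance}
Let $0<\rho<1$. For $1\le i\le k$, let $A_i\subset\R$ be a non-empty finite set such that the intervals $a+[0,\rho]$, $a\in A_i$, are disjoint and lie in $[0,1]$. Put $d_i^*:=\log\#A_i/\log(1/\rho)$, and fix a number $\omega_i\neq0$. Take independent random vectors $a_l$, uniform on $\prod A_i$, and $e_l$, uniform on $\prod\{0,\omega_i\}$, and put
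$$X_n:=\sum_{0\le l<n}\rho^la_l,\qquad Y_n:=\sum_{0\le l<n}\rho^le_l .$$
For a function $\varphi$ on $\R^m$, write $\varphi_\delta(t):=\delta^{-m}\varphi(t/\delta)$. Define an operator $L_s$, together with its powers, by
$$L_s^n\varphi(t):=\E\,\varphi_{\rho^n}\big(t-\pi_s(X_n+Y_n)\big).$$
In Section 4 this will be a normalized sum of $\varphi$ over the renormalizations of $(s,t)$. The following theorem is our tool.

\begin{theorem}\label{mix}
Suppose that $d_1^*,\dots,d_k^*$ satisfy \eqref{R}, and let $\varphi$ be a smooth probability density on $\R^m$ with compact support. For almost every $s\in\R_+^k$, the law $\nu_s$ of $\pi_s(X_\infty+Y_\infty)$ has a continuous density, and $L_s^n\varphi$ converges to it uniformly.
\end{theorem}

The proof follows the set of points where convergence is slow. In passing from a scale $\delta$ to $\delta^2$, averaging in $s$ essentially squares the measure of this set. The digits $e_l$ then gain a further fixed power of $\delta$. After finitely many steps the set is too small to be non-empty. The averaging is a count of pairs in the manner of Kaufman [K] and C\'ordoba [C]. The device of setting aside a thin convolution factor is taken from Shmerkin [S1].

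Throughout the section, $s$ stays in a fixed compact subset of $\R_+^k$. The constants $C$, and a large radius $R$, may depend on this subset. When a scale $\delta$ and a small $\eps>0$ are given, $A\lesssim B$ means that $A\le C\delta^{-C'\eps}B$ for all small $\delta$, with $C'$ independent of $\eps$.

\begin{lemma}\label{pairs}
Suppose that the $v_i$ span $\R^m$. Let $\delta=\rho^n$, let $Z$ be a cube of parameters with side $h\le\delta$, and let $Z'\subset Z$ and $G\subset B(0,R)\subset\R^m$ be measurable. Suppose that $p,q,\sigma>0$ satisfy, for all $s\in Z'$ and all $t,y,i$,
$$\Prob(|\pi_sX_n-t|\le R\delta)\le q,\qquad
\Prob\big(|\pi_sX_n-t|\le R\delta,\ |X_{n,i}-y|\le\sigma\big)\le \frac p{2k}.$$
Then the sets $\widehat G_s:=\{t\mid \Prob(t-\pi_sX_n\in\delta G)\ge p\}$ satisfy
$$\int_{Z'}|\widehat G_s|\,ds\le C|Z|\,\frac{q\delta^m}{p^2}\Big(\frac{\delta}{h\sigma}\Big)^m|G|^2 .$$
\end{lemma}

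\noindent\textbf{Proof.} Fix $s^*\in Z'$. Let $X_n'$ be an independent copy of $X_n$, and put $z:=X_n'-X_n$. Let $\Pi$ be the event that $\min_i|z_i|>\sigma$ and $|\pi_{s^*}z|\le C\delta$. By the first hypothesis, $\Prob(\Pi)\le Cq$.

Let $s\in Z'$ and $t\in\widehat G_s$. By the second hypothesis, with probability at least $p^2/2$ both $t-\pi_sX_n$ and $t-\pi_sX_n'$ lie in $\delta G$ and $\min|z_i|>\sigma$. In that case $\Pi$ occurs. Integration in $t$ gives
$$|\widehat G_s|\le 2p^{-2}\delta^m\,\E\big[\mathbf 1_\Pi\,|G\cap(G+\delta^{-1}\pi_sz)|\big].$$
Choose $m$ indices for which the $v_i$ are independent, and fix the other coordinates of $s$. On $\Pi$, the map $s\mapsto\delta^{-1}\pi_sz$ is affine in the $m$ chosen coordinates, with Jacobian at least $C^{-1}(\sigma/\delta)^m$. Since $\int|G\cap(G+y)|\,dy=|G|^2$, the lemma follows by integrating over $Z$. $\Box$

\medskip
We next obtain the hypotheses of this lemma. For $J\subset\{1,\dots,k\}$, put
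$$\pi^J_sx:=\sum_{j\in J}s_jx_jv_j,\qquad Q_n^J(s):=\max_t\Prob(|\pi_s^JX_n-t|\le\rho^n).$$
For $l\le n$ and $i\in J$ we have
\begin{gather}
Q_n^J\le C\,Q_l^J\,Q_{n-l}^J,\label{sub}\\
\Prob\big(|\pi^J_sX_n-t|\le\rho^n,\ |X_{n,i}-y|\le\rho^l\big)\le C\rho^{ld_i^*}\,Q_l^{J\setminus i}\,Q_{n-l}^J.\label{sub2}
\end{gather}
Indeed, $|\pi^J_sX_n-t|\le\rho^n$ confines $\pi_s^JX_l$ to a ball of radius $C\rho^l$, and it has probability at most $Q^J_{n-l}$ given $X_l$. The extra condition in \eqref{sub2} leaves at most four values for $X_{l,i}$, each of probability $\rho^{ld_i^*}$. Each of these values confines $\pi_s^{J\setminus i}X_l$ to a ball of radius $C\rho^l$.

By \eqref{sub}, the limit
$$\beta^J(s):=\lim_{n\to\infty}\frac{\log Q_n^J(s)}{n\log\rho}\ \in[0,\rk J]$$
exists. For sums of two Cantor sets, such exponents are computed in [S2] by means of an inverse theorem. For almost every $s$ there is a direct argument in any codimension.

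\begin{lemma}\label{frost}
For almost every $s$ and every $J$,
$$\beta^J(s)\ge\min_{I\subset J}\Big(\sum_{i\in I}d_i^*+\rk(J\setminus I)\Big).$$
\end{lemma}

\noindent\textbf{Proof.} By induction on $\#J$, it suffices to prove that almost everywhere $\beta^J$ is at least the smallest of the numbers $\rk J$ and $d_i^*+\beta^{J\setminus i}$, $i\in J$. We do not use \eqref{R}, so we may suppose that $J=\{1,\dots,k\}$ and that the $v_i$ span $\R^m$, with $m\ge1$. Write $\beta=\beta^J$. If the assertion fails, there is $\kappa\in(0,1)$ such that, on a set $E$ of positive measure,
\begin{equation}\label{gap}
\beta\le m-\kappa,\qquad \beta\le d_i^*+\beta^{J\setminus i}-\kappa\quad\text{for all } i .
\end{equation}
Let $n$ run through the powers of $2$, put $\delta=\rho^n$, and define
$$G_n(s,\eps):=\big\{t\mid\Prob(|\pi_sX_n-t|\le\delta^{1-\eps})\ge\delta^{\beta(s)+\eps}\big\},$$
$$\Gamma(s):=\sup_{0<\eps<1}\ \liminf_{n}\frac{\log|G_n(s,\eps)|}{\log\delta}.$$
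These sets lie in $B(0,R)$ and shrink as $\eps$ decreases. For large $n$ they contain a ball of radius $\delta$. Thus $0\le\Gamma\le m$.

After replacing $E$ by a subset of positive measure, we find $\Gamma_0$ and $\eps_1>0$ such that, on $E$,
$$\Gamma(s)\le\Gamma_0+\kappa/8,\qquad |G_n(s,\eps_1)|\le\delta^{\Gamma_0}$$
for all $n$ beyond a fixed bound. Take $\eps$ much smaller than $\eps_1$ and $\kappa^2$. Shrinking $E$ again, we may suppose that on $E$ the function $\beta$ is within $\eps$ of a constant $b$, and that $Q_l^I\le C\rho^{l(\beta^I-\eps)}$ for all $l$ and $I$.

Let $Z$ be a cube of side $\delta$ containing a point $s^*\in E$, and put $G:=G_n(s^*,\eps_1)$. Let $s\in Z\cap E$ and $t\in G_{2n}(s,\eps)$. Write $X_{2n}=X_n+\delta X_n'$ and $y:=(t-\pi_sX_n)/\delta$. The event
$$|\pi_sX_n'-y|\le\delta^{1-2\eps}$$
has probability $\gtrsim\delta^{2b}$. It implies $|y|\le R$, which has probability $\lesssim\delta^b$. Its conditional probability given $X_n$ is always $\lesssim\delta^b$. When $y\notin G$ this conditional probability is $\lesssim\delta^{b+\eps_1}$, because $|\pi_sX'_n-\pi_{s^*}X'_n|\le C\delta$. It follows that $\Prob(y\in G)\gtrsim\delta^b$.

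So $G_{2n}(s,\eps)\subset\widehat G_s$ with $p=\delta^{b+C'\eps}$. We apply Lemma~\ref{pairs} with $Z'=Z\cap E$, $h=\delta$, $q\lesssim\delta^b$ and $\sigma=\delta^{\kappa/(4m)}$. Its second hypothesis holds because, by \eqref{sub2} and \eqref{gap}, the probability in question is $\lesssim\delta^b\sigma^\kappa$. Summing over a grid of cubes gives
$$\int_E|G_{2n}(s,\eps)|\,ds\lesssim\delta^{m-b-\kappa/4+2\Gamma_0}\lesssim\delta^{2\Gamma_0+3\kappa/4}.$$
By the Borel--Cantelli lemma, almost every $s\in E$ has $|G_{2n}(s,\eps)|\le\delta^{2\Gamma_0+\kappa/2}$ for all large $n$. Then $\Gamma(s)\ge\Gamma_0+\kappa/4$, a contradiction. $\Box$

\medskip
From now on the $d_i^*$ satisfy \eqref{R}. Choose $\kappa\in(0,1]$ so that all the left sides in \eqref{R} are at least $m+\kappa$, and put
$$\chi:=\frac{\kappa}{8(m+1)}.$$
Taking $I=\{1\}$ in \eqref{R} shows that the $v_i$ span $\R^m$. By Lemma~\ref{frost}, for $J=\{1,\dots,k\}$ and almost every $s^0$, we have $\beta^J(s^0)\ge m$ and $d_i^*+\beta^{J\setminus i}(s^0)\ge m+\kappa$.

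These bounds extend, with a small loss, to a neighborhood of such a point $s^0$. Given $\eps>0$, choose $l$ with $CQ_l^I(s^0)<\rho^{l(\beta^I(s^0)-\eps)}$ for all $I$, where $C$ is the constant in \eqref{sub}. Since $Q_l^I$ is upper semicontinuous, the same upper bound holds near $s^0$. Iterating \eqref{sub} and using \eqref{sub2}, we get an open cube $\mathcal O\ni s^0$ on which, for all $n,t,y,i$, with $\delta=\rho^n\le\sigma\le1$,
\begin{equation}\label{F}
\begin{split}
\Prob(|\pi_sX_n-t|\le R\delta)&\lesssim\delta^m,\\
\Prob\big(|\pi_sX_n-t|\le R\delta,\ |X_{n,i}-y|\le\sigma\big)&\lesssim\delta^m\sigma^\kappa .
\end{split}
\end{equation}

The digits $e_l$ enter through the following count of large Fourier coefficients, which is of Erd\H{o}s--Kahane type (see [PSS]).

\begin{lemma}\label{fourier}
There are an integer $r\ge1$ and $\gamma\in(0,\chi/4]$ with the following property. Let $\Delta=\rho^N$, let $P$ be the set of integers of one residue class modulo $r$ in $[0,(1-2^{-r})N)$, and let $\eta$ be the law of $\pi_s\sum_{l\in P}\rho^le_l$. Then
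$$\big|\{\xi\in\R^m\mid\ |\xi|\le\Delta^{-1-\gamma},\ |\hat\eta(\xi)|>\Delta^\gamma\}\big|\le C\Delta^{-3\chi/4}.$$
\end{lemma}

\noindent\textbf{Proof.} Choose $r$ so that $b:=\rho^{-r}\ge2$ and $m(2^{-r}+\log11/\log b)\le\chi/4$. Choose $q\ge m$ so that $|\cos\pi x|^q\le1/b$ whenever $\operatorname{dist}(x,\mathbb Z)\ge1/b$, and put $\gamma:=\chi/(4q)$.

For every interval $W$ of length $b^n$,
$$\int_W\prod_{j=1}^n|\cos(\pi x/b^j)|^q\,dx\le11^n .$$
To see this, cover $W$ by $\lceil b\rceil$ consecutive intervals of length $b^{n-1}$. On all but at most nine of them, $x/b^n$ stays at distance at least $1/b$ from $\mathbb Z$. So the suprema of the last factor add up to at most $11$, and induction applies.

Now $|\hat\eta(\xi)|=\prod_i\prod_{l\in P}|\cos(\pi\rho^ls_i\omega_i\langle v_i,\xi\rangle)|$. Keep $m$ indices with independent $v_i$, and use the corresponding $\langle v_i,\xi\rangle$ as coordinates. With $n=\#P$, the number $b^n$ is comparable to $\Delta^{-1+2^{-r}}$. Hence
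$$\int_{|\xi|\le\Delta^{-1-\gamma}}|\hat\eta|^q\,d\xi\le C\big(\Delta^{-1-\gamma}b^{-n}11^n\big)^m\le C\Delta^{-m\gamma-\chi/4}\le C\Delta^{-\chi/2}.$$
Chebyshev's inequality finishes the proof. $\Box$

\begin{proposition}\label{decay}
Let $\psi$ be a smooth function on $\R^m$ with compact support and $\int\psi=0$. For almost every $s$, the norms $\|L_s^N\psi\|_\infty$ tend to zero exponentially.
\end{proposition}

\noindent\textbf{Proof.} Put $\chi_j:=2\chi+j\gamma$, and choose $j_*$ with $\chi_{j_*}\ge m+1$. Choose $\theta_0>0$ with
\begin{equation}\label{theta}
(2+2m+2m/\kappa)\,\theta_0\le\gamma/2,
\end{equation}
and put $\theta_j:=8^{-j}\theta_0$. Fix $\eps$ much smaller than $\theta_{j_*}$. Countably many cubes $\mathcal O$ satisfying \eqref{F} cover almost all parameters, so we work in one of them.

For a large $n$ and $0\le j\le j_*$, put $N_j:=2^jn$ and $\delta_j:=\rho^{N_j}$. For $j\ge1$, let $H_j$ be the set of integers in $(2^{-r}N_j,N_j]$ that are congruent to $j$ modulo $r$. These sets are pairwise disjoint. Let $\eta_j$ be the law of $\pi_s\sum\rho^le_l$, the sum being over the $l$ with $N_j-l\in H_j$. Lemma~\ref{fourier} applies to $\eta_j$ with $N=N_j$. Define
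\begin{gather*}
g_0(t):=\E\,\psi_{\delta_0}(t-\pi_sX_{n}),\\
h_{j+1}(t):=\E\,(g_j)_{\delta_j}(t-\pi_sX_{N_j}),\qquad g_{j+1}:=\eta_{j+1}*h_{j+1}.
\end{gather*}
Then $g_j(t)=\E\,\psi_{\delta_j}(t-\pi_s(X_{N_j}+Y))$, where $Y$ is the part of $Y_{N_j}$ with $N_j-l\in H_1\cup\dots\cup H_j$. The same formula without $H_j$ gives $h_j$. In particular, $L_s^{N_j}\psi$ is an average of translates of $g_j$. All these functions are supported in $B(0,R)$, and by \eqref{F},
\begin{equation}\label{lip}
|g_j|+|h_j|\lesssim1,\qquad |\nabla_{s,t}\,g_j|+|\nabla_{s,t}\,h_j|\lesssim\delta_j^{-1}.
\end{equation}
We prove by induction on $j$ that, for almost every $s\in\mathcal O$ and all large $n$,
\begin{equation}\label{ind}
\big|\{|g_j|>\delta_j^{\theta_j}\}\big|\le\delta_j^{\chi_j}.
\end{equation}

\textbf{Step 1: the case $j=0$.} Write $\delta=\delta_0$ and $\sigma=\delta^{1/(2m+2)}$. Let $\Psi(y):=\int\psi(x)\psi(x+y)\,dx$, which has integral zero. With $z$ the difference of two independent copies of $X_n$, we have $\|g_0\|_2^2=\E\,\Psi_\delta(\pi_sz)$. By \eqref{F}, the values of $z$ with $\min|z_i|\le\sigma$ contribute $\lesssim\sigma^\kappa=\delta^{4\chi}$.

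Let $w\ge0$ be smooth, with compact support in $\mathcal O$. If $\min|z_i|>\sigma$, the change of variables used in Lemma~\ref{pairs} shows that the image of $w\,ds$ under $s\mapsto\pi_sz$ has a density with Lipschitz constant at most $C\sigma^{-m-1}$. Since $\int\Psi=0$,
$$\Big|\int w(s)\Psi_\delta(\pi_sz)\,ds\Big|\le C\delta\sigma^{-m-1}=C\delta^{1/2}.$$
So $\int w\|g_0\|_2^2\,ds\lesssim\delta^{4\chi}$. As $w$ is arbitrary, the Borel--Cantelli lemma gives $\|g_0\|_2^2\le\delta^{3\chi}$ for almost every $s\in\mathcal O$ and all large $n$. This implies \eqref{ind}, because $2\theta_0\le\chi$.

\textbf{Step 2: from $g_j$ to $h_{j+1}$.} Assume \eqref{ind} for $j$. Write $\delta=\delta_j$, $\theta=\theta_j$, $\Delta=\delta^2=\delta_{j+1}$ and
$$S_s:=\{|h_{j+1}|>\delta^{\theta/2}\}.$$
Let $Z$ be a cube of side $\delta^{1+2\theta}$, and let $Z'$ be the set of $s\in Z\cap\mathcal O$ for which \eqref{ind} holds at the present $n$. If $Z'$ is non-empty, pick $s^*\in Z'$, and let $G$ be the set in \eqref{ind} for $s^*$. By \eqref{lip}, we have $|g_j|\le2\delta^\theta$ outside $G$, for all $s\in Z'$. Together with \eqref{F} this gives
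$$|h_{j+1}(t)|\lesssim\delta^\theta+\delta^{-m}\,\Prob(t-\pi_sX_{N_j}\in\delta G).$$
Hence $S_s\subset\widehat G_s$ with $p=\delta^{m+\theta}$. By \eqref{F}, Lemma~\ref{pairs} applies with $q\lesssim\delta^m$ and $\sigma=\delta^{2\theta/\kappa}$. In view of \eqref{theta}, it gives
$$\int_{Z'}|S_s|\,ds\lesssim|Z|\,\delta^{2\chi_j-\gamma/2}.$$
Sum over a grid of cubes and apply the Borel--Cantelli lemma. For almost every $s\in\mathcal O$ and all large $n$, we obtain
$$|S_s|\le\delta^{2\chi_j-\gamma}=\Delta^{\chi_j-\gamma/2}.$$

\textbf{Step 3: from $h_{j+1}$ to $g_{j+1}$.} Let $\phi:=\max(|h_{j+1}|-\delta^{\theta/2},0)$. This function vanishes outside $S_s$, and $\phi\lesssim1$, $|\nabla\phi|\lesssim\Delta^{-1}$. Split the frequencies into the set of Lemma~\ref{fourier}, the rest of the ball $|\xi|\le\Delta^{-1-\gamma}$, and the exterior of this ball. Plancherel's theorem gives
\begin{align*}
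\|\eta_{j+1}*\phi\|_2^2&\le C\Delta^{-3\chi/4}\|\phi\|_1^2+\Delta^{2\gamma}\|\phi\|_2^2+C\Delta^{2+2\gamma}\|\nabla\phi\|_2^2\\
&\lesssim\Delta^{-3\chi/4}|S_s|^2+\Delta^{2\gamma}|S_s|\ \lesssim\ \Delta^{\chi_j+3\gamma/2},
\end{align*}
where we used $\chi_j\ge2\chi$ and $\gamma\le\chi/4$. Now $|g_{j+1}|\le\delta^{\theta/2}+\eta_{j+1}*\phi$. So wherever $|g_{j+1}|>\Delta^{\theta_{j+1}}=\delta^{\theta/4}$, we have $\eta_{j+1}*\phi\ge\delta^{\theta/2}$. The set of such points has measure $\lesssim\Delta^{\chi_j+3\gamma/2-\theta/2}$, which is at most $\Delta^{\chi_{j+1}}$ for large $n$. This completes the induction.

\textbf{Step 4: conclusion.} Take $j=j_*$, $\delta=\delta_j$ and $\theta=\theta_j$. If $|g_j(t)|>2\delta^\theta$ at some point, then by \eqref{lip} we have $|g_j|>\delta^\theta$ on a ball of radius $\delta^{1+2\theta}$. For large $n$ this ball has measure greater than $\delta^{m+1}$, contrary to \eqref{ind}. Thus $\|L_s^N\psi\|_\infty\le2\rho^{\theta N}$ for all large multiples $N$ of $2^{j_*}$. The other $N$ are handled by the bound $\|L_sg\|_\infty\le\rho^{-m}\|g\|_\infty$. $\Box$

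\medskip
\noindent\textbf{Proof of Theorem~\ref{mix}.} For any $\psi$, the function $\nu_s*\psi_{\rho^n}$ is an average of translates of $L_s^n\psi$ by vectors of length at most $C\rho^n$. Proposition~\ref{decay} with $\psi=\varphi_\rho-\varphi$ shows that $\nu_s*\varphi_{\rho^n}$ converges uniformly, for almost every $s$. The limit is a continuous density for $\nu_s$. Moreover, $\rho^n\partial_iL_s^n\varphi=L_s^n\partial_i\varphi$ tends to zero uniformly, by the same proposition. Hence so does $L_s^n\varphi-\nu_s*\varphi_{\rho^n}$. $\Box$

\section{Construction of recurrent sets}
We first treat general linear systems, and then intersections.

\begin{theorem}\label{linear}
Let $v_1,\dots,v_k\in\R^m$ and $\zeta>0$. The set of tuples in $\mathcal P$ satisfying \eqref{R} has an open and dense subset $\mathcal U$ with the following property. Let $K\in\mathcal U$ and $x\in K$. Let $F$ be a $C^1$ map from a neighborhood of $x$ to $\R^m$, with $DF(x)=A\pi_s$, where $A$ is invertible and all $s_i\ne0$. Then $F(x)$ is a limit of stable values of $F$ on $K$ of order $\sum d_i-m-\zeta$.

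In particular, for all such $s$, the stable values of $\pi_s$ form an open subset of $\R^m$ that is dense in $\pi_s(K)$.
\end{theorem}

\noindent\textbf{Proof.} Condition \eqref{R} is unchanged when the signs of the $v_i$ are changed. Since we may intersect $2^k$ open and dense sets, it suffices to treat $s\in\R_+^k$.

Call a tuple \emph{resonant} if $r_{i,a}=\lambda^{p_{i,a}}$ for some $\lambda\in(0,1)$ and positive integers $p_{i,a}$. Resonant tuples are dense in $\mathcal P$. We fix a resonant tuple $K^0$ satisfying \eqref{R}, and find open sets of tuples with the required property arbitrarily near $K^0$.

\textbf{Step 1: words with equal ratios.} The \emph{type} of a word lists how many times each letter occurs in it. We pass to words of a single type, as in [PS]. Let $\zeta'>0$ be small. For each $i$, choose a positive rational probability vector $(q_{i,a})_a$ so near $(r_{i,a}^{d_i})_a$ that
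$$\frac{\sum_aq_{i,a}\log q_{i,a}}{\sum_aq_{i,a}\log r_{i,a}}>d_i-\zeta'.$$
For a large and sufficiently divisible integer $N$, the numbers
$$n_{i,a}:=\frac{Nq_{i,a}}{\sum_bq_{i,b}\,p_{i,b}}$$
are integers larger than all the $p_{i,b}$. For every $i$, the words of type $(n_{i,a})_a$ have the same ratio $\rho:=\lambda^N$.

Let $\mathcal D_i$ be the set of words of this type that end in $12$ or $21$, and put $\mathcal D:=\prod\mathcal D_i$. Let $A_i$ be the set of translation parts of the words of $\mathcal D_i$ that end in $12$. Replacing the final $12$ by $21$ adds a fixed number $\omega_i\ne0$ to the translation part. So we are in the setting of Section 3, and $X_n+Y_n$ has the law of $b_u$, for $u$ uniform in $\mathcal D^n$. By Stirling's formula, $d_i^*>d_i-\zeta'$ for large $N$. We take $\zeta'$ so small that the $d_i^*$ satisfy \eqref{R} and $\sum d_i^*>\sum d_i-\zeta/4$.

For each $i$, choose also two words $w_i^+$ and $w_i^-$, of types
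$$\big(n_{i,1}\pm p_{i,2},\ \ n_{i,2}\mp p_{i,1},\ \ n_{i,3},\ \dots\big).$$
They too have ratio $\rho$. For $\sigma\in\{+,-\}^k$, let $w^\sigma$ be the tuple $(w_i^{\sigma_i})_i$.

\textbf{Step 2: recurrence of the position.} Take a countable family of smooth probability densities with compact support, such that every non-empty open set contains the support of one of them. Choose $s^0\in\R_+^k$ for which Theorem~\ref{mix} holds for the whole family. Let $B$ be a closed ball on which the density of $\nu_{s^0}$ is positive. For each $\sigma$, pick $\varphi^\sigma$ in the family with support in
$$O^\sigma:=\pi_{s^0}b_{w^\sigma}+\rho\operatorname{int}B .$$
For large $n$, the functions
$$L^n_{s^0}\varphi^\sigma(t)=\rho^{-nm}(\#\mathcal D)^{-n}\sum_{u\in\mathcal D^n}\varphi^\sigma\big(\rho^{-n}(t-\pi_{s^0}b_u)\big)$$
are bounded below on $B$ by a positive constant independent of $n$. Hence, for every $t\in B$ and every $\sigma$, at least
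$$M:=\big\lceil C^{-1}\rho^{-n(\sum d_i^*-m)}\big\rceil$$
tuples $u\in\mathcal D^n$ satisfy $\rho^{-n}(t-\pi_{s^0}b_u)\in O^\sigma$. With $c:=\rho^{n+1}$, this means that
$$T_{uw^\sigma}(s^0,t)\in\{s^0\}\times\operatorname{int}B .$$
The boxes of these $M$ tuples $uw^\sigma$ are disjoint. Fix $n$ so large that $\log M/\log(1/c)>\sum d_i-m-\zeta/2$. From now on $n$, $c$, $M$ and all the words are fixed.

By compactness of $B$, there are $\delta>0$ and a neighborhood $\mathcal N$ of $K^0$ in $\mathcal P$ with the following property. Put
$$S:=\big\{s\in\R^k_+\mid\ |\log(s_i/s_i^0)|\le\delta\text{ for all } i\big\}.$$
For every tuple in $\mathcal N$, every $(s,t)\in S\times B$ and every $\sigma$, the second component of $T_{uw^\sigma}(s,t)$ lies in $\operatorname{int}B$ for at least $M$ tuples $u\in\mathcal D^n$. We may also suppose that \eqref{R} holds throughout $\mathcal N$, and that $\log M/\log(1/c)>\sum d_i-m-\zeta$ there.

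\textbf{Step 3: recurrence of the scales.} For small $\tau_i>0$, multiply $r_{i,1}$ by $\exp(\tau_in_{i,2})$ and $r_{i,2}$ by $\exp(-\tau_in_{i,1})$, leaving the other ratios as they are. This gives a tuple $K^1\in\mathcal N$, as near $K^0$ as we wish. The words of $\mathcal D_i$ still have ratio $\rho$. The word $w_i^\pm$ now has ratio $\rho\exp(\pm\mu_i)$, where
$$\mu_i:=\tau_i(p_{i,1}n_{i,1}+p_{i,2}n_{i,2})\in(0,\delta).$$
So $T_{uw^\sigma}$ adds $\sigma_i\mu_i$ to $\log s_i$. Given $s\in S$, choose $\sigma_i=+$ if $s_i\le s_i^0$, and $\sigma_i=-$ otherwise. The new scales then lie in $\operatorname{int}S$. By Step 2,
$$\mathcal L:=S\times B$$
is $(c,M)$-recurrent for $K^1$, and therefore for all $K\in\mathcal P$ near $K^1$.

The quotient $\log r_{i,1}/\log r_{i,2}$ is strictly monotone in $\tau_i$, so we may suppose that it is irrational for every $i$. Then finitely many positive multiples of $\log r_{i,1}$ are $(\delta/4)$-dense modulo $\log r_{i,2}$. Consequently, for all $K$ near $K^1$:

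\smallskip
$(*)$ the numbers $a\log r_{i,1}+b\log r_{i,2}$, with integers $a,b\ge0$, meet every interval of length $\delta$ that lies far enough to the left.

\smallskip
\textbf{Step 4: entering the recurrent set.} Let $K\in\mathcal N$ be near $K^1$ as in Step 3, and let $x,F,A,s$ be as in the statement. Choose a tuple of long words whose box contains $x$. By $(*)$, for every sufficiently small $c_*>0$ we can extend these words by letters $1$ and $2$ to a tuple $u$ such that $s':=sr_u/c_*\in S$. Take $t\in B$, and put
$$y:=F(b_u)+c_*At,\qquad H:=c_*^{-1}A^{-1}(F\circ f_u-y).$$
Then $H(0)=-t$. The vector $r_u/c_*=s'/s$ is bounded, and $f_u(\Lambda^k)$ shrinks to $x$ as the initial words get longer. So $DH-\pi_{s'}$ tends to zero uniformly on $\Lambda^k$, and $y$ tends to $F(x)$.

Once $H$ is within $\delta_1/2$ of $\pi_{s'}-t$, with $\delta_1$ as in Proposition~\ref{stab}, fix $u$ and $c_*$. The proposition then applies to $c_*^{-1}A^{-1}(\widetilde F\circ\tilde f_u-\tilde y)$, for all $\widetilde K,\widetilde F,\tilde y$ near $K,F,y$. The map $\tilde f_u$ is bi-Lipschitz and sends $\widetilde K$ into itself. Thus $y$ is a stable value of order $\sum d_i-m-\zeta$. $\Box$

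\begin{theorem}\label{main}
Let $D=d_1+\dots+d_k-(k-1)$, regarded as a function on $\mathcal P$.

{\rm i)} For every $\zeta>0$, an open and dense subset of $\{D>0\}$ consists of tuples with stable intersection, for which moreover
$$\dim_H(\widetilde K_1\cap\dots\cap\widetilde K_k)\ge D-\zeta$$
for all nearby regular Cantor sets. No tuple with $D<0$ has stable intersection.

{\rm ii)} For a residual set of tuples in $\mathcal P$, either $D>0$ and $K_1\cap\dots\cap K_k$ has Hausdorff dimension $D$, or $D<0$ and $K_1\cap\dots\cap K_k=\{0,1\}$.
\end{theorem}

\noindent\textbf{Proof.} i) Take $m=k-1$, let $v_1,\dots,v_{k-1}$ be the standard basis, and let $v_k=-(1,\dots,1)$. With $\mathbf 1:=(1,\dots,1)\in\R^k$, we have $\pi_{\mathbf 1}x=(x_i-x_k)_{i<k}$. If $D<0$, then $\pi_{\mathbf 1}(K)$ has measure zero, so arbitrarily small translations of the $K_i$ have empty intersection.

Any $k-1$ of the $v_i$ are independent. So \eqref{R} says that $\sum_{i\in I}(1-d_i)<1$ for all $I$, which is equivalent to $D>0$. Let $\mathcal U$ be given by Theorem~\ref{linear} for $\zeta/2$. We pass from a radial projection to a common point as in [Yu]. The map
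$$F(x):=(x_i/x_k)_{i<k},\qquad x\in(1/2,3/2)^k,$$
has derivative $\pi_{\mathbf 1}$ at the point $\mathbf 1\in K$. For $K\in\mathcal U$, its stable values of order $D-\zeta/2$ therefore form a non-empty open subset of $\R_+^{k-1}$.

Suppose also that the $k$ numbers $1/\log r_{i,1}$ are linearly independent over $\mathbb Q$. This holds on a dense subset of $\mathcal U$. By Kronecker's theorem, one of these stable values has the form
$$y=\big(r_{k,1}^{N_k}/r_{i,1}^{N_i}\big)_{i<k},$$
with positive integers $N_i$. For $\widetilde K$ near $K$, put
$$\widetilde F_i(x):=y_i+\frac{\tilde f_{i,1}^{\,N_i}(x_i)-\tilde f_{k,1}^{\,N_k}(x_k)}{r_{i,1}^{N_i}\,x_k},\qquad i<k,$$
where the exponents on the maps denote iteration. The map $\widetilde F$ equals $F$ when $\widetilde K=K$, and it is $C^1$ near $F$ in general. So the set of $x\in\widetilde K$ with $\widetilde F(x)=y$ is non-empty and has dimension at least $D-\zeta/2$. For such $x$, the $k$ numbers $\tilde f_{i,1}^{\,N_i}(x_i)$ have a common value $z\in\bigcap\widetilde K_i$, and $x$ is a Lipschitz function of $z$. Hence $\bigcap\widetilde K_i$ is non-empty and has dimension at least $D-\zeta/2$. Since $D$ is continuous, the assertion of i) holds on a neighborhood of $K$ in $\mathcal P$.

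ii) The set $\{D=0\}$ is closed and nowhere dense. By i), the intersection has dimension at least $D$ on a residual subset of $\{D>0\}$. The remaining assertions follow from a first moment count.

Deform a set with $\ell$ branches by adding $\tau x$ to $f_1(x)$, $\tau(1-x)$ to $f_\ell(x)$, and $\tau$ to each of the other maps. If $z(\tau)$ is the left endpoint of a cylinder, induction on the length of the word gives
$$z'(\tau)\ge\min\big(z(\tau),1-z(\tau)\big).$$
Given $K$ and $\eps>0$, deform each $K_i$ with its own parameter $|\tau_i|\le\tau_0$. For small $\tau_0$ and every $\delta\in(0,1)$, the $i$-th set is covered by $C\delta^{-d_i-\eps}$ cylinders of length at most $\delta$, whose words do not depend on $\tau_i$.

Fix $j\ge2$, a small $\delta$, one such cylinder for each $i$, and $\tau_k$. If the cylinders have a common point in $[1/j,1-1/j]$, the inequality above confines each of $\tau_1,\dots,\tau_{k-1}$ to an interval of length $Cj\delta$. So the mean number of $k$-tuples of cylinders with such a common point is $O_j(\delta^{-D-k\eps})$. Apply the Borel--Cantelli lemma along $\delta=2^{-n}$. For almost every $(\tau_i)$, the intersection has dimension at most $D+(k+1)\eps$ if this number is positive, and it equals $\{0,1\}$ if this number is negative.

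Consequently, for every $j\ge2$, the tuples with no common point in $[1/j,1-1/j]$ are dense in $\{D<0\}$. Likewise, the tuples whose intersection has a finite cover by open intervals $W$ with $\sum|W|^{D+1/j}<1/j$ are dense in $\{D>0\}$. Both conditions are open, because the intersection depends upper semicontinuously on the tuple. Intersecting over $j$ proves ii). $\Box$

\medskip
Yu conjectured that a product of $k$ homogeneous self-similar sets, with independent ratios and dimension greater than $k-1$, has a radial projection with non-empty interior from every point [Yu]. The same conclusion holds for generic affine tuples.

\begin{proposition}
For an open and dense set of tuples with $D>0$, the radial projection of $K_1\times\dots\times K_k$ from every point of $\R^k$ has non-empty interior in the sphere.
\end{proposition}

\noindent\textbf{Proof.} Take the $v_i$ and $\mathcal U$ as in the last proof, and let $K\in\mathcal U$. Given $z\in\R^k$, choose $x\in K$ with $x_i\ne z_i$ for all $i$. In a chart of the sphere, the derivative at $x$ of the projection from $z$ has kernel $\R(x-z)$. So it equals $A\pi_s$, with $A$ invertible and $s_i=1/(x_i-z_i)$, and Theorem~\ref{linear} applies. $\Box$

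\medskip
Step 3 in the proof of Theorem~\ref{linear} needs two ratios in each set that can be varied independently. Our results therefore do not cover homogeneous sets, such as those in Yu's conjecture or in Graham's question. The construction also gives no lower bound for the measure of the open sets.

\begin{openprob}
Do the tuples with stable intersection have full Lebesgue measure in $\{D>0\}$, for every $k\ge3$?
\end{openprob}

\section*{References}
\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

[ARW] A. Algom, F. Rodriguez Hertz, Z. Wang, \textit{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

[C] A. C\'ordoba, \textit{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. {\bf 99} (1977), 1--22.

[HKY] B. R. Hunt, I. Kan, J. A. Yorke, \textit{When Cantor sets intersect thickly}, Trans. Amer. Math. Soc. {\bf 339} (1993), 869--888.

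[K] R. Kaufman, \textit{On Hausdorff dimension of projections}, Mathematika {\bf 15} (1968), 153--155.

[L] J. E. L\'opez, \textit{Stable projections of Cartesian products of regular Cantor sets}, doctoral thesis, IMPA, 2012.

[LM] J. E. L\'opez, C. G. Moreira, \textit{A generalization of Marstrand's theorem for projections of cartesian products}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 32} (2015), 833--840; arXiv:1107.0424.

[MY] C. G. Moreira, J.-C. Yoccoz, \textit{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. {\bf 154} (2001), 45--96.

[N] S. Newhouse, \textit{The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms}, Publ. Math. IH\'ES {\bf 50} (1979), 101--151.

[P] M. Pourbarat, \textit{Stable intersection of middle-$\alpha$ Cantor sets}, arXiv:1306.5879.

[PS] Y. Peres, P. Shmerkin, \textit{Resonance between Cantor sets}, Ergodic Theory Dynam. Systems {\bf 29} (2009), 201--221.

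[PSS] Y. Peres, W. Schlag, B. Solomyak, \textit{Sixty years of Bernoulli convolutions}, in Fractal Geometry and Stochastics II, Birkh\"auser, 2000, 39--65.

[S1] P. Shmerkin, \textit{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. {\bf 24} (2014), 946--958.

[S2] P. Shmerkin, \textit{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. {\bf 189} (2019), 319--391.

[STY] S. Sandberg-Clark, K. Taylor, A. Yavicoli, \textit{Arithmetic-progression gap sets in Cantor sets}, arXiv:2608.14998.

[T] Y. Takahashi, \textit{Sums of two self-similar Cantor sets}, J. Math. Anal. Appl. {\bf 477} (2019), 613--626.

[Ya] A. Yavicoli, \textit{A survey on Newhouse thickness, fractal intersections and patterns}, arXiv:2212.02023.

[Yu] H. Yu, \textit{Fractal projections with an application in number theory}, arXiv:2004.05924.

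\end{document}
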